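# Orders on Λ-trees and finite presentation of tree-free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dicks and Šunić proved that a group acting on an oriented simplicial tree, with trivial edge stabilizers and left-orderable vertex stabilizers, preserves a total order on the tree. We prove the same for Λ-trees over every ordered abelian group Λ, with no finiteness assumption. The main step is a sharp bound, $3n-1$, on the rational rank of the length function of such an action of an $n$-generated group. Consequently, every group acting freely and without inversions on a Λ-tree is left-orderable, which answers a question of Chiswell, and every finitely generated such group is finitely presented. We also extend the Dicks–Šunić order to the ends of a simplicial tree.

## 1. Introduction

Throughout, Λ is a totally ordered abelian group, $\mathbb R^k$ is ordered lexicographically, and actions on Λ-trees are isometric. A group is *Λ-free* if it acts freely and without inversions on a Λ-tree. A subgroup $P\le G$ is *relatively convex* if $G/P$ has a $G$-invariant total order.

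### Previous results

Dicks and Šunić [DS] construct a canonical total order on the vertices of an oriented tree with *local orders*, that is, with a total order on the edges at each vertex. They deduce the result quoted in the abstract, and with it Vinogradov's theorem on free products.

Antolín, Dicks and Šunić [ADS] allow edge stabilizers that are relatively convex in the adjacent vertex stabilizers. Chiswell [C2], building on work of Bludov and Glass, characterizes the graphs of groups with left-orderable fundamental group. For free products of countable left-orderable groups, Chen and Lodha [CL] construct *relative stackings*. These are actions on the line in which a prescribed cyclically reduced word, not a proper power, fixes a point whose trajectory has no repetitions.

Less is known beyond simplicial trees. Chiswell asked whether every Λ-free group is bi-orderable, or at least one-sidedly orderable [C1, §5.5, Question 3].

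- Bi-orderability can fail (O Rourke [O]).
- Finitely generated $\mathbb R^k$-free groups are finitely presented (Guirardel [G1]), and $\mathbb R^k$-free groups are left-orderable (Chiswell [C2]).
- *Finitely presented* Λ-free groups are $\mathbb R^k$-free for some $k$, and hence left-orderable (Kharlampovich, Myasnikov and Serbin [KMS1, KMS2]).

To my knowledge, left-orderability of all Λ-free groups and finite presentability of the finitely generated ones have both remained open.

### New results

An action has *trivial segment stabilizers* if no nontrivial element maps a nondegenerate segment onto itself.

**Theorem A.** *Let $G$ act with trivial segment stabilizers on a Λ-tree $X$ with more than one point. The following are equivalent.*

1. *Every point stabilizer is left-orderable.*
2. *$G$ is left-orderable.*
3. *$X$ has a $G$-invariant total order.*

*When they hold, the centralizer of every hyperbolic element is relatively convex in $G$.*

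For $\Lambda=\mathbb Z$, the equivalence is the theorem of [DS] on group actions. Unlike theirs, our orders are not given by an explicit formula. The passage to arbitrary Λ rests on the following bound.

**Theorem B.** *Let $G$ be a torsion-free group generated by $n\ge1$ elements, acting with trivial segment stabilizers on a Λ-tree $X$. For every $x_0\in X$,*
$$\dim_{\mathbb Q}\operatorname{span}_{\mathbb Q}\{d(x_0,gx_0):g\in G\}\le 3n-1,$$
*where the span is taken in $\Lambda\otimes\mathbb Q$. The bound is sharp for every $n$.*

**Corollary C.** *Every $n$-generated Λ-free group is $\mathbb R^{3n-1}$-free and finitely presented. Every Λ-free group is locally indicable, and hence left-orderable.*

The second ingredient of Theorem A strengthens the tree-ordering theorem of [DS] itself.

**Theorem D.** *Let $T$ be an oriented simplicial tree with local orders. The Dicks–Šunić order extends to a total order on the set of vertices and ends of $T$ that is invariant under all automorphisms preserving the orientation and the local orders.*

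### Sources of the methods

Theorem B is modelled on the bound of Gaboriau and Levitt [GL] for free groups acting on $\mathbb R$-trees. From them we take the idea of an index and the reduction modulo 2. We also use systems of partial isometries [GLP] and folding in the style of Stallings [S]. The new point is that a fold cannot increase the index, over any Λ (Proposition 4.2). This comes from an algebraic identity (Lemma 3.2), which for $\Lambda=\mathbb Z$ belongs to the classical theory of minimal polynomial bases [F]. The fixed-point step in Theorem D parallels the use of the intermediate value theorem in [CL].

## 2. Preliminaries

We use three elementary facts; see [ADS, §2].

- **(R1)** A $G$-set has an invariant total order if and only if all its stabilizers are relatively convex.
- **(R2)** Relative convexity is transitive.
- **(R3)** A subgroup $P$ is relatively convex in $G$ if and only if $P\cap H$ is relatively convex in $H$ for every finitely generated $H\le G$.

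For basic facts on Λ-trees see [C1] or [G1, §2]. A *direction* at $x$ is a class of nondegenerate segments $[x,y]$, two being equivalent if they overlap nondegenerately.

Call an action *admissible* if the group is torsion-free and no nontrivial element fixes two points. For torsion-free groups, this is equivalent to having trivial segment stabilizers. An admissible action has no inversions, and

$$\text{no nontrivial element fixes a direction or interchanges two directions.}\tag{1}$$

Hence the fixed point of an elliptic element $g\ne1$ is the midpoint of every segment $[y,gy]$. It follows that passing to an invariant subtree preserves admissibility, the type of each element, and the family of nontrivial point stabilizers. The same holds for extension of scalars along an embedding $\Lambda\hookrightarrow\Lambda'$, since hyperbolic elements stay hyperbolic and old points acquire no new directions.

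**Lemma 2.1.** *Consider an admissible action of $G$.*

*(a) A subgroup preserving a nondegenerate linear subtree $L$ acts faithfully on $L$ by translations. Its nontrivial elements are hyperbolic, with axes containing $L$.*

*(b) If $g$ is hyperbolic, its centralizer $C(g)$ is abelian and equals the stabilizer of its axis. Every nontrivial element of $C(g)$ has the same axis and centralizer as $g$.*

*(c) If $g$ is hyperbolic, $C(g)$ is a maximal solvable subgroup.*

*Proof.* (a) The subtree $L$ is isometric to a convex subset of Λ, so its isometries are translations or reflections. An element acting as a reflection would have trivial square, which is excluded.

(b) The group $C(g)$ preserves the axis of $g$, whose stabilizer is abelian by (a). Also by (a), the axes of two commuting hyperbolic elements contain each other.

(c) Let $B\supseteq C(g)$ be solvable, and let $A\ne1$ be an abelian normal subgroup of $B$. If $A$ contained a nontrivial elliptic element, it would have a unique fixed point. This point would be fixed by $B$, which is impossible. So the nontrivial elements of $A$ are hyperbolic with a common axis, which $B$ preserves. Thus $B$ is abelian and $B=C(g)$. ∎

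## 3. A balance lemma

Let $R=\mathbb F_2[\Lambda]$ be the group algebra, with monomials $t^\lambda$. It is a domain; let $F$ be its field of fractions. The least exponent defines a valuation $v$ on $R$, which extends to $F$. Write $f(0)\in\mathbb F_2$ for the residue of an element with $v(f)\ge0$.

**Lemma 3.1.** *Let $Q,P_1,\dots,P_r\in R$ have nonnegative exponents, with $Q(0)=1$, and let $\gamma\ge0$ in Λ. There are $q,p_1,\dots,p_r\in R$, with all exponents in $[0,\gamma]$, such that $q(0)=1$ and $v(qP_i/Q-p_i)>\gamma$ for all $i$.*

*Proof.* Write $Q=Q_0+Q_1$, where $Q_0$ collects the terms $t^\lambda$ such that $k\lambda\le\gamma$ for every positive integer $k$. Choose a power $h$ of 2 with $v(Q_1^h)>\gamma$, and put $q=Q_0^h=Q^h+Q_1^h$. Then $q(0)=1$, the exponents of $q$ lie in $[0,\gamma]$, and
$$qP_i/Q=P_iQ^{h-1}+Q_1^hP_i/Q.$$
Let $p_i$ be the sum of the terms of $P_iQ^{h-1}$ with exponent at most $\gamma$. ∎

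**Lemma 3.2.** *Let $N\le R^m$ be an $R$-submodule and let $\ell_1,\dots,\ell_m\ge0$. Let $Z$ be the $\mathbb F_2$-space of vectors in $N$ whose $j$-th coordinate has all exponents in $[0,\ell_j]$, for every $j$. Define $\alpha,\omega:Z\to\mathbb F_2^m$ by taking, in coordinate $j$, the coefficient of $t^0$ and of $t^{\ell_j}$ respectively. Then*
$$\dim\alpha(Z)=\dim_F\operatorname{span}_F Z=\dim\omega(Z).$$

*Proof.* Choose $z_1,\dots,z_r\in Z$ whose images form a basis of $\alpha(Z)$. After permuting coordinates, we may assume that $\alpha(Z)$ projects isomorphically onto the first $r$ coordinates. The first $r$ coordinates of the $z_i$ then form a matrix whose determinant $Q$ has $Q(0)=1$. In particular, the $z_i$ are independent over $F$.

Let $z\in Z$. By Cramer's rule there are $P_i\in R$, with nonnegative exponents, such that
$$w=z-\sum_i(P_i/Q)z_i$$
vanishes in its first $r$ coordinates. Suppose $w\neq0$, and let $\gamma\ge0$ be the least valuation of a coordinate of $w$. Take $q,p_i$ from Lemma 3.1 and put
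$$y=qz-\sum_i p_iz_i=qw+\sum_i(qP_i/Q-p_i)z_i.$$
The first expression shows that $y\in N$ and that its $j$-th coordinate has exponents at most $\gamma+\ell_j$. The second shows that all exponents are at least $\gamma$, and that $t^{-\gamma}y$ and $t^{-\gamma}w$ have the same residue. So $t^{-\gamma}y\in Z$, and $\alpha(t^{-\gamma}y)$ is a nonzero vector whose first $r$ coordinates vanish. This is a contradiction.

Thus $w=0$, proving the first equality. The second follows from the first by the semilinear substitution $t^\lambda\mapsto t^{\ell_j-\lambda}$ in coordinate $j$. ∎

## 4. Folding and the rank bound

In this section $G=\langle s_1,\dots,s_n\rangle$ acts admissibly on a Λ-tree $X$, and $x_0\in X$.

### 4.1. Bands and the index

Put $s_0=1$. Let $D$ be the disjoint union of copies $I_i$ of the segments $[x_0,s_ix_0]$, for $0\le i\le n$, and let $\pi:D\to X$ be the natural map. A *germ* at $x\in I_i$ is a direction at $x$ in $I_i$.

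A *band* is an isometry $\varphi:A\to B$ between closed subsegments of $D$, possibly single points, together with a label $g\in G$ such that $\pi\varphi=g\pi$ on $A$. Each $x\in A$ gives a *strand*, which is an edge from $x$ to $\varphi x$ labelled $g$. Each direction of $A$ at $x$ gives a *germ edge* of this strand, joining that germ to its image and also labelled $g$. A strand is *interior* if $x$ is not an endpoint of $A$. It then has two germ edges.

Let $E$ be any set of strands taken from finitely many bands. It defines a graph on the points of $D$ and a graph on the germs. Their components are the *point classes* and the *germ classes*. Composing labels along a path gives its *holonomy*, an element of $G$ carrying the image in $X$ of its start to the image of its finish. By (1), closed paths of germ edges have trivial holonomy. Call a point class *free* if all its closed paths have trivial holonomy.

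Both graphs lift to $G\times D$: an edge from $x$ to $y$ labelled $g$ lifts to the edges from $(h,x)$ to $(hg^{-1},y)$. The image $h\pi(x)$, a point or a direction of $X$, is constant on each lifted component. A component over a free class contains exactly one lift of each point of that class, and $G$ permutes these components simply transitively.

Choose a finite set $M\subset D$ containing the endpoints of all the $I_i$ and of the domains and ranges of the bands. Define the *index*
$$\iota(E)=\#\{\text{germ classes containing a germ at a point of }M\}-2\,\#\{\text{free point classes meeting }M\}.$$

This does not depend on $M$. To see this, add a point $x$ to $M$.

- Suppose the class of $x$ meets $M$. A shortest path from $x$ to $M$ uses only interior strands, so it carries both germs at $x$ to germs at $M$. Neither count changes.
- Otherwise, all strands in the class are interior. Closed paths at $x$ permute its two germs, so they have trivial holonomy by (1). We gain one free class and two distinct germ classes.

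For fixed $M$, the equivalences and failures of freeness that determine $\iota(E)$ are witnessed by finitely many finite paths. Hence

$$\text{if }E'\subseteq E,\text{ then }\iota(E)=\iota(E'\cup C)\text{ for some finite }C\subseteq E.\tag{2}$$

Suppose we add one strand $e$ to $E$, having put its ends in $M$. Let $\eta\in\{0,1\}$ be the decrease in the number of free classes, and $\varepsilon\geq0$ the decrease in the number of germ classes. The index changes by $2\eta-\varepsilon$. Call $e$ *redundant* if an $E$-path joins its ends with holonomy equal to its label. A redundant strand has $\eta=0$.

**Lemma 4.1.** *If $\eta=1$, then $\varepsilon$ equals the number of germ edges of $e$. In particular, adding an interior strand never increases the index, and preserves it only if $(\eta,\varepsilon)$ is $(1,2)$ or $(0,0)$.*

*Proof.* If a germ edge of $e$ joins germs that are already equivalent, then $e$ is redundant by (1), so $\eta=0$. The only other possible failure is that $e$ has two germ edges, from $x^+$ to $y^+$ and from $x^-$ to $y^-$, joining the same two germ classes. There are two cases.

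If $x^+\sim x^-$ and $y^+\sim y^-$, then neither the class of $x$ nor that of $y$ is free. So $\eta=0$.

Otherwise there are paths from $y^-$ to $x^+$ and from $y^+$ to $x^-$. Then $x$ and $y$ lie in one class. If $\eta=1$, this class is free, so the two paths have the same holonomy $h$. If $g$ is the label of $e$, then $hg$ interchanges $\pi(x^+)$ and $\pi(x^-)$, contradicting (1). ∎

### 4.2. Folds

Now let $E$ consist of all the strands of finitely many bands. A *fold* for $E$ is a new band $\varphi$, with nondegenerate domain $[u,p]$, whose strand at $u$ is redundant for $E$.

**Proposition 4.2.** *Adding a fold does not increase the index.*

*Proof.* Identify the strands of $\varphi$ with the points $s\in[u,p]$. For $s\ne p$, let $s^+$ be the germ edge pointing towards $p$. For $s\ne u$, let $s^-$ be the one pointing towards $u$. Write $\partial s^\pm$ for the sum of the two ends of $s^\pm$ in the $\mathbb F_2$-space with basis the germ classes of $E$.

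Add the strands in three stages: first $u$, then all interior strands, and finally $p$. By Lemma 4.1 and (2), the first two stages do not increase the index. The third increases it by at most 1, and does not increase it if the ends of $p^-$ are already equivalent.

We may therefore assume that the first two stages leave the index unchanged. Then $\partial u^+=0$, and adding $u$ changes no component of any of the graphs, lifted or not. Moreover,
$$\iota(E\cup C)=\iota(E)\quad\text{for every finite }C\subset(u,p).\tag{3}$$
It remains to show that the ends of $p^-$ are equivalent after the second stage.

**Step 1.** *For finite $C\subset(u,p)$, we have $\sum_{s\in C}\partial s^+=0$ if and only if $\sum_{s\in C}\partial s^-=0$.*

Add the strands of $C$ to $E$ one at a time. By (3), each has $(\eta,\varepsilon)=(1,2)$ or $(0,0)$. Let $B$ be the set of those of the first kind. The vectors $\partial b^+,\partial b^-$, for $b\in B$, are linearly independent. Strands of the second kind are redundant, and the ends of their germ edges are already connected using $E\cup B$.

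Let $\Gamma$ be the graph whose vertices are the components of the lifted point graph of $E$, and whose edges are the lifts of the strands in $B$. Define $\Gamma'$ in the same way using germs.

The graph $\Gamma$ is a forest. Indeed, when $b\in B$ is added, one of its ends lies in a class $O$ that is free at that moment. If the other end is outside $O$, each component over $O$ meets exactly one new edge. If the other end is in $O$, fix a component $\Theta$ over $O$. The new edges then join $h\Theta$ to $hk\Theta$, for $h\in G$ and a fixed $k\ne1$. Since $k$ has infinite order, they arrange these components in bi-infinite lines. Neither case creates a cycle.

The two germ edges of a lifted strand lie over different directions of $X$, and hence in different components of $\Gamma'$. So the natural map $\Gamma'\to\Gamma$ sends reduced paths to reduced paths.

Fix a lift of $s\in C$. The ends of its germ edge $s^+$ are joined by a reduced path in $\Gamma'$, as are those of $s^-$. Since $\Gamma$ is a forest, the two paths project to the same geodesic. They lie over different directions of $X$, so they use opposite germ edges over each edge of that geodesic. Hence the linear involution exchanging $\partial b^+$ and $\partial b^-$, for all $b\in B$, sends $\partial s^+$ to $\partial s^-$. This proves Step 1.

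**Step 2.** *Applying the balance lemma.*

Take each nondegenerate $I_i$ with both of its orientations. Give each oriented segment the coordinate measuring distance from its initial point, and form the free $R$-module on these oriented segments.

List every nondegenerate band of $E$ twice, once with each orientation of its domain. List $\varphi$ last, only once, oriented from $u$ to $p$. Suppose the list has $m$ entries and the $j$-th has length $\ell_j$. For suitable oriented segments $a_j,b_j$ and offsets $\lambda_j,\mu_j$, it maps the point of $a_j$ with coordinate $\lambda_j+s$ to the point of $b_j$ with coordinate $\mu_j+s$, for $0\le s\le\ell_j$. Put
$$N=\Big\{(f_1,\dots,f_m)\in R^m:\ \sum_j f_j\,(t^{\lambda_j}a_j+t^{\mu_j}b_j)=0\Big\}.$$
Let $Z,\alpha,\omega$ be as in Lemma 3.2, and put $Z^+=\ker\omega$ and $Z^-=\ker\alpha$.

Read $t^\lambda a$ as the *positive* germ of $a$ at coordinate $\lambda$. This identifies $Z^+$ with the space of finite mod 2 cycles in the graph formed by all germ edges of $E$ and the edges $s^+$. Reading $t^\lambda a$ as the *negative* germ identifies $Z^-$ with the corresponding space for all germ edges of $E$ and the edges $s^-$.

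Let $W,W^+,W^-$ be the projections of $Z,Z^+,Z^-$ to the last coordinate, and regard their elements as finite subsets of $[u,p]$. By the preceding description,
$$W^+=\Big\{C\subset[u,p):\sum_{s\in C}\partial s^+=0\Big\},\qquad W^-=\Big\{C\subset(u,p]:\sum_{s\in C}\partial s^-=0\Big\}.$$
If $Z_0$ is the kernel of $Z\to W$, then
$$\dim Z/Z^\pm=\dim Z_0/(Z_0\cap Z^\pm)+\dim W/W^\pm.$$
Apply Lemma 3.2 to $N$ and to $N\cap(R^{m-1}\times0)$. It shows that the first two dimensions are finite and independent of the sign. So $W^+$ and $W^-$ have the same finite codimension in $W$.

By Step 1, the members of $W^+$ contained in $(u,p)$ and the members of $W^-$ contained in $(u,p)$ form the same subspace $W^\circ$. Since $\{u\}\in W^+$, this subspace has codimension 1 in $W^+$. It therefore has codimension 1 in $W^-$, so some member of $W^-$ contains $p$. This says that the ends of $p^-$ are connected using $E$ and interior strands of $\varphi$, as required. ∎

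### 4.3. Proof of Theorem B

We may assume that $G$ does not fix $x_0$. Fix a finite set $\Omega\subset G$. It suffices to place the distances $d(x_0,gx_0)$, for $g\in\Omega$, in a subgroup of Λ of rank at most $3n-1$.

**The initial system.** Let $E_0$ consist of $2n$ one-point bands. They send the point $I_0$ to the initial point of $I_i$ with label 1, and to the terminal point of $I_i$ with label $s_i$, for $1\le i\le n$. All endpoints then lie in the class of $I_0$, which we call the *base class*. If $I_1,\dots,I_n$ are nondegenerate, this class is free and has $2n$ germs. Otherwise it has at most $2n-2$ germs. In both cases $\iota(E_0)\le2n-2$.

**Tightening.** A *route* is a finite sequence of nondegenerate oriented segments $\sigma_1,\dots,\sigma_k$ in $G\times D$, in which the terminal point of each is connected, in the lifted point graph, to the initial point of the next. A word for $g\in\Omega$ gives a route for $E_0$ whose image in $X$ runs from $x_0$ to $gx_0$.

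Suppose the images of $\sigma_j\subset\{h\}\times D$ and $\sigma_{j+1}\subset\{h'\}\times D$ backtrack. Match the maximal terminal part of $\sigma_j$ and initial part of $\sigma_{j+1}$ that have the same image. This defines a band labelled $h'^{-1}h$. It is a fold, because its strand at the corner is redundant. Add this band and delete the two matched parts. The result is a route for the new system, with the same endpoints in $X$.

Either $k$ decreases, or $k$ stays fixed and the number of backtracking corners decreases. So after finitely many folds the route does not backtrack, and its image is the segment $[x_0,gx_0]$. Do this for each $g\in\Omega$ in turn, and call the final system $E$. By Proposition 4.2,
$$\iota(E)\le2n-2.$$
Take $M$ to be exactly the set of endpoints of the $I_i$ and of the domains and ranges of the bands. At every stage, the endpoints of the segments of our routes project into the current set $M$.

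**Counting classes.** Call a point class *branching* if one of its lifted components has germs with three different images in $X$. This property persists when bands are added.

Every point of $M$ lies in the base class or in a branching class. To check this inductively, consider a new fold. The points $u$ and $\varphi u$ are already in $M$, and $p$ and $\varphi p$ become equivalent. If one of the two route segments is used up, then $p$ or $\varphi p$ is already in $M$. Otherwise, maximality of the match supplies three different directions at $p$.

In a lifted component over a free class, germs with different images in $X$ project to different germ classes. So a free branching class contributes at least $3-2=1$ to $\iota(E)$. A nonfree branching class also contributes at least 1. The base class has a germ, so it contributes at least $-1$. Hence at most $2n-1$ classes other than the base class meet $M$.

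**Reduction modulo 2.** For $x\in D$, put $c(x)=d(x_0,\pi x)$. Let $\Delta$ be the subgroup of Λ generated by $c(M)$. It is free abelian of finite rank. It contains $d(x_0,gx_0)$ for $g\in\Omega$, because this is the total length of a tightened route. Put
$$U=2\Delta+\langle d(x_0,s_ix_0):1\le i\le n\rangle.$$

Each band acts on coordinates by $c\mapsto\pm c+a$, with $a\in\Delta$. We claim that $a\in U$. This is clear for $E_0$. For a new fold, $u$ and $\varphi u$ are connected by earlier strands. By induction $c(\varphi u)\equiv c(u)\pmod U$, and the claim follows.

Thus $c$ is constant modulo $U$ on each class meeting $M$, and is zero modulo $U$ on the base class. So $\Delta/U$ is generated by at most $2n-1$ elements, and
$$\operatorname{rank}\Delta=\dim_{\mathbb F_2}\Delta/2\Delta\le(2n-1)+n.$$

**Sharpness.** Take a finite connected graph of rank $n$ with one vertex of valence 1 and all other vertices of valence 3. It has $3n-1$ edges. Give them rationally independent positive real lengths. Let the fundamental group act on the universal cover, and let $x_0$ be a lift of the vertex of valence 1. Every vertex is a median of points in the orbit of $x_0$. So every edge length is a rational combination of the distances $d(x_0,gx_0)$. ∎

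**Corollary 4.3.** *An admissible action of an $n$-generated group can be replaced by an admissible action on an $\mathbb R^{3n-1}$-tree with the same hyperbolic elements and the same nontrivial point stabilizers.*

*Proof.* Extend scalars to $\Lambda\otimes\mathbb Q$, and let $\Lambda'$ be the span in Theorem B. The points of the convex hull of $Gx_0$ whose distance from $x_0$ lies in $\Lambda'$ form an invariant $\Lambda'$-tree. It contains the fixed point of each elliptic $g\ne1$, since this is the midpoint of $[x_0,gx_0]$. By Hahn's embedding theorem, $\Lambda'$ embeds as an ordered group in $\mathbb R^{3n-1}$. Extend scalars again. ∎

**Proof of Corollary C.** A free action without inversions is admissible. By Corollary 4.3, an $n$-generated Λ-free group is therefore $\mathbb R^{3n-1}$-free. Guirardel [G1] proved that a finitely generated $\mathbb R^k$-free group is finitely presented, and has first Betti number at least 2 unless it is cyclic. So every nontrivial finitely generated subgroup of a Λ-free group maps onto $\mathbb Z$. Left-orderability follows from the Burns–Hale theorem [BH]. ∎

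## 5. Ordering the ends of a tree

**Proof of Theorem D.** Let $G$ be the group of automorphisms in the statement. It suffices to order each $G$-orbit of ends invariantly, since we can then place these orbits, in any order, after the vertices.

Pass to the barycentric subdivision, using the orientation to order the two edges at each midpoint. Give the original vertices type 0 and the midpoints type 1. For distinct edges $e,f$ at a vertex, put $\epsilon(e,f)=1$ if $e\succ f$ in the local order, and $\epsilon(e,f)=-1$ otherwise.

Fix a function $\sigma:\mathbb Z\to\{\pm1\}$. Given an end $\xi$, direct all edges away from $\xi$. A *counter* for $\xi$ is an integer-valued function $c$ on the edges such that $c(e)$ is congruent modulo 2 to the type of the head of $e$, and
$$c(f)=c(e)+\sigma(c(e))\,\epsilon(e,f)\quad\text{whenever $f$ immediately follows $e$.}\tag{4}$$
Any solution of these conditions along a ray to $\xi$ extends uniquely to a counter.

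**Comparing counters.** Let $c,c'$ be counters for distinct ends $\xi,\xi'$. At a vertex $v$ of the line joining them, let $e$ and $e'$ be the edges towards $\xi$ and $\xi'$. The numbers $a=c(e)$ and $a'=c'(e')$ have the same parity, and (4) gives
$$(c-c')(e)=a-a'+\sigma(a')\epsilon(e,e'),\qquad (c-c')(e')=a-a'+\sigma(a)\epsilon(e,e').$$
Both numbers have the sign of $a-a'$ if $a\ne a'$. Both equal $\sigma(a)\epsilon(e,e')$ if $a=a'$. So $c-c'$ has a constant nonzero sign along the line. Write $c>c'$ if this sign is positive.

At $v$, this rule compares $(a,e)$ with $(a',e')$ lexicographically, with the local order reversed when $\sigma(a)=-1$. Counters for three distinct ends can all be compared at the median of those ends. So the rule is transitive on such triples. It is also $G$-invariant.

It is therefore enough to find, for each $\xi$, a function $\sigma$ and a counter $c$ for $\xi$ that is fixed by $G_\xi$. The assignment $g\xi\mapsto gc$ then orders the orbit of $\xi$.

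**Finding an invariant counter.** Each element of $G_\xi$ shifts a ray to $\xi$, which gives a homomorphism $G_\xi\to\mathbb Z$. An element of its kernel fixes a ray pointwise, and hence fixes every counter for $\xi$. If the homomorphism is trivial, take $\sigma\equiv1$. The recursion (4) is then reversible, so a counter exists.

Otherwise, choose $w\in G_\xi$ whose shift generates the image and which translates away from $\xi$. Let $e_0,e_1,\dots,e_k=we_0$ be consecutive edges of its axis. The number $k$ is even. Put $r=\sum_{j=1}^k\epsilon(e_{j-1},e_j)$, and choose $\kappa=\pm1$ with $\kappa r\ge0$. Set $\sigma(a)=\kappa$ for $a<0$, and $\sigma(a)=-\kappa$ for $a\ge0$.

Each step of (4) is weakly increasing on each parity class. The $k$ steps from $e_0$ to $e_k$ therefore define a weakly increasing self-map $\Phi$ of the parity class allowed at $e_0$. We have
$$\Phi(a)=a+|r|\quad(a\ll0),\qquad \Phi(a)=a-|r|\quad(a\gg0).$$
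So $\Phi$ maps a finite interval into itself and, being weakly increasing, has a fixed point. This gives a $w$-periodic solution of (4) along the axis. Its extension is fixed by $w$ and by the kernel, and hence by $G_\xi$. ∎

**Corollary 5.1.** *Let a group act without inversions on a simplicial tree, with each edge stabilizer relatively convex in the stabilizers of both its endpoints. Then all vertex stabilizers and all end stabilizers are relatively convex.*

*Proof.* There is an invariant orientation, and (R1) provides invariant local orders. Apply Theorem D and (R1). ∎

The statement about vertices is the theorem of [ADS] mentioned in the introduction.

## 6. Proof of Theorem A

The action is faithful, and a group acting faithfully by order-preserving bijections on a totally ordered set is left-orderable. So condition 3 implies condition 2, which clearly implies condition 1.

Assume condition 1. There are no inversions, since an inversion interchanges two points. An element of finite order is therefore elliptic, and hence trivial. So the action is admissible.

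For $H\le G$, call the following subgroups of $H$ *special*: the trivial subgroup, the point stabilizers $H_x$, and the centralizers $C_H(h)$ of hyperbolic elements $h\in H$. Call $H$ *good* if all its special subgroups are relatively convex in $H$. By (R1), it suffices to prove that $G$ is good.

By Lemma 2.1, a special subgroup meets any subgroup $K$ in a special subgroup of $K$. So by (R3), a group is good if its finitely generated subgroups are good. Abelian subgroups of $G$ are good: they are torsion-free, and each of their special subgroups is trivial or the whole group.

**Lemma 6.1.** *Let $H\le G$ act without inversions on a simplicial tree $S$. Suppose that the vertex stabilizers are good, and that each edge stabilizer is abelian and relatively convex in both adjacent vertex stabilizers. Then the following are relatively convex in $H$: the trivial subgroup, every centralizer $C_H(h)$ with $h\in H$ hyperbolic in $X$, and every $H_x$ that fixes a vertex of $S$.*

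*Proof.* A special subgroup that fixes a vertex is special in the stabilizer of that vertex. It is therefore relatively convex in $H$, by Corollary 5.1 and (R2).

If the abelian group $C_H(h)$ fixes no vertex, it fixes an end $\xi$. The kernel of the shift map $H_\xi\to\mathbb Z$ is an increasing union of abelian groups, so $H_\xi$ is solvable. By Lemma 2.1(c), $C_H(h)=H_\xi$. Now apply Corollary 5.1. ∎

A *transverse covering* of an $\mathbb R$-tree is a family of nondegenerate closed subtrees, any two meeting in at most one point, such that every arc is covered by finitely many of them. The bipartite incidence graph between the points and the members of the covering is a simplicial tree. It is the skeleton of [G1, §4] with some leaves added.

We use the following special case of the Main Theorem of [G2], in its relative form [G2, Theorem 5.1].

**Guirardel's theorem.** *Let a finitely generated group $H$ act minimally on an $\mathbb R$-tree $T$ with no global fixed point, and let $P\le H$ fix a point. Suppose that pointwise stabilizers of tripods are trivial, and that any arc with nontrivial pointwise stabilizer has the same pointwise stabilizer as all its nondegenerate subarcs. Then one of the following holds.*

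*(i) $H$ splits nontrivially over the trivial group, with $P$ conjugate into a vertex group.*

*(ii) $T$ has an invariant transverse covering whose members $Y$ are simplicial trees, lines, or of Seifert type. The last means that the action of the stabilizer $H_Y$, modulo its kernel, is dual to an arational measured foliation on a compact 2-orbifold.*

### The induction

By Corollary 4.3, it suffices to prove that every group $H$ acting admissibly on an $\mathbb R^k$-tree $X$, with left-orderable point stabilizers, is good. We use induction on $k$, the case $k=0$ being immediate. For fixed $k$, we may assume that $H$ is finitely generated, and we use a second induction on its minimal number of generators.

Identify points of $X$ at *infinitesimal* distance, meaning a distance in the convex subgroup $\mathbb R^{k-1}$. The quotient is an $\mathbb R$-tree $T$. For $a\in T$, the stabilizer $H_a$ acts on the fibre over $a$, which is an $\mathbb R^{k-1}$-tree. So $H_a$ is good. We may thus assume that $H$ fixes no point of $T$. Replacing $X$ by the preimage of the minimal subtree, we may also assume that $T$ is minimal.

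**Arc stabilizers.** Let $J=[a,b]$ be a nondegenerate arc of $T$. Join the fibres over $a$ and $b$ by a segment of $X$, and delete its points in those two fibres. The result is a linear subtree $L_J$ that depends only on $J$.

Suppose $h\ne1$ fixes $J$ pointwise. Then $h$ preserves $L_J$. By Lemma 2.1, $h$ is hyperbolic in $X$, its axis contains $L_J$, and the pointwise stabilizer of $J$ is
$$\{g\in C_H(h):g\text{ has infinitesimal translation length}\}=C_{H_{a'}}(h)\qquad\text{for every }a'\in J.\tag{5}$$
This group does not change when $J$ is replaced by a subarc. Also, the interior of every arc fixed by $h$ lies in the image of its axis, so $h$ fixes no tripod. Thus Guirardel's theorem applies.

Fix a special subgroup of $H$ whose relative convexity we wish to prove. Apply Guirardel's theorem with $P$ equal to this subgroup if it is a point stabilizer, and with $P=1$ otherwise.

In case (i), we have $H=H_1*H_2$ or $H=H_1*\mathbb Z$. By Grushko's theorem the vertex groups have fewer generators than $H$, so they are good. Lemma 6.1 finishes this case.

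In case (ii), we show that $H$ is good. Replace the simplicial members of the covering by their edges, and let $S$ be the incidence tree. Each $H_x$, for $x\in X$, fixes a vertex $a\in T$ of $S$. There are two kinds of members $Y$.

**Linear members.** If $Y$ is linear, then $H_Y$ preserves the linear subtree $\bigcup_{J\subseteq Y}L_J$. So $H_Y$ is abelian, hence good, and it acts on $Y$ by translations. The stabilizer of an edge $(a,Y)$ of $S$ is the kernel of this action, so it is relatively convex in $H_Y$. By (5), it is special in $H_a$, so it is relatively convex there too.

**Surface members.** If $Y$ is not linear, it is of Seifert type. The kernel of its action fixes a tripod and is trivial. Since $H$ is torsion-free, $H_Y=\pi_1\Sigma$ for a compact surface $\Sigma$, and $\chi(\Sigma)<0$.

We use the standard properties of the tree dual to an arational foliation: its nontrivial point stabilizers are exactly the boundary subgroups, and each of these fixes exactly one point. A boundary subgroup need not be relatively convex in the adjacent group $H_a$, so we change the splitting.

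The surface $\Sigma$ is not a pair of pants. Otherwise $\pi_1\Sigma$ would have generators $f,g$ with $f,g,fg$ elliptic, and would fix a point of $Y$. Nor is $\Sigma$ a projective plane with two holes. Otherwise there would be hyperbolic generators $f,g$ with both $fg$ and $fg^{-1}$ elliptic, whereas in an $\mathbb R$-tree one of these products has translation length at least the sum of those of $f$ and $g$ [CM].

Hence $\Sigma$ contains a two-sided simple closed curve $\gamma$ that is not boundary-parallel and bounds neither a disc nor a Möbius band. Indeed, take a two-sided nonseparating curve if there is one, and otherwise a curve enclosing exactly two holes. The element $\gamma$ generates its own centralizer in $\pi_1\Sigma$. It is hyperbolic in $Y$, and hence in $X$. Its centralizer in $H$ preserves its axis in $T$, and therefore preserves $Y$. Thus
$$C_H(\gamma)=\langle\gamma\rangle.\tag{6}$$

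**Changing the splitting.** Choose such a curve for each orbit of surface members. Equivariantly replace each surface vertex of $S$ by the Bass–Serre tree obtained by cutting $\Sigma$ along $\gamma$. This is possible because the incident edge groups are elliptic in that tree. Call the new edges *$\gamma$-edges*.

Let $S_1$ be a component left after deleting the $\gamma$-edges, and let $K$ be its stabilizer. We claim that $K$ is good.

A new vertex of $S_1$ has stabilizer $\pi_1\Sigma'$, where $\Sigma'$ is a component of $\Sigma$ cut along $\gamma$. At least one boundary circle of $\Sigma'$ comes from $\gamma$. So $\pi_1\Sigma'$ is the free product of a free group and one boundary subgroup for each circle of $\partial\Sigma'\cap\partial\Sigma$. Replace the vertex by a tree for this free splitting, with trivial edge groups and with the conjugates of these boundary subgroups as its only nontrivial vertex groups.

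Each such boundary subgroup fixes exactly one point $a\in Y$. Its vertex is therefore incident to exactly one edge with nontrivial stabilizer, namely $(a,Y)$, and that edge has the same stabilizer as the vertex. Collapse all these edges. This absorbs the boundary vertices into the vertices $a$ without changing the groups $H_a$.

In the resulting $K$-tree, each vertex group is trivial, or some $H_a$, or some $H_Y$ with $Y$ linear. Each edge group is trivial or belongs to an edge at a linear member. So the hypotheses of Lemma 6.1 hold.

A nontrivial $K_x$ fixes some vertex $a\in T$. This vertex lies in $S_1$, since otherwise $K_x$ would fix a $\gamma$-edge, whose stabilizer has no nontrivial element elliptic in $X$. By Lemma 6.1, $K$ is good.

Finally, collapse every component $S_1$ to a point. We obtain an $H$-tree with good vertex groups, in which every $H_x$ fixes a vertex. By (6), its edge groups are cyclic and special in the adjacent vertex groups, so they are relatively convex there. By Lemma 6.1, $H$ is good. This completes both inductions and proves Theorem A. ∎
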